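\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Hausdorff, box and packing dimensions of sums of rotated sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sk}{\mathfrak{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand\ubd{\overline{\mbox{\rm dim}}_{\rm B}}
\newcommand\lbd{\underline{\mbox{\rm dim}}_{\rm B}}
\newcommand\pkd{\mbox{\rm dim}_{\rm P}}
\newcommand\hdd{\mbox{\rm dim}_{\rm H}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $E,F\subset\R^n$ be non-empty Borel sets, where $n\geq2$. We prove that $E+gF$ has Hausdorff dimension at least $\min\{\hdd E+\hdd F,n\}$ for almost every orthogonal map $g$. This is the dimension form of Mattila's problem on intersections under rigid motions. For compact sets, the box-counting dimensions of $E+gF$ almost surely equal the $n$-box dimension profiles of $E\times F$. Both results come from a sharp restricted projection theorem for the maps $(x,y)\mapsto x-gy$, which we deduce in every dimension from the three-dimensional Kakeya theorem of Wang and Zahl. It also shows that the Hausdorff, box and packing dimensions of the images of any compact subset of $\R^{2n}$ are almost surely constant on $SO(n)$.
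\end{abstract}

\section{Introduction}

By the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat75}, almost every orthogonal projection of a Borel set $G$ onto an $m$-dimensional subspace has Hausdorff dimension $\min\{\hdd G,m\}$. For box-counting and packing dimensions the almost sure value is a {\it dimension profile} \cite{FH,How}; see \cite{Fal70} for a survey. Falconer \cite{Fal} expressed the box profiles of a compact set through the kernels and capacities
$$
\phi_r^s(p)=\min\Big\{1,\Big(\frac r{|p|}\Big)^s\Big\},\qquad
\frac1{C_r^s(G)}=\inf_\mu\iint\phi_r^s(p-q)\,d\mu(p)\,d\mu(q),
$$
where $\mu$ runs over the probability measures on $G$. The profiles $\lbd^sG$ and $\ubd^sG$ are the lower and upper limits of $\log C^s_r(G)/(-\log r)$ as $r\to0$. He showed that the $m$-profiles bound the box dimensions of every Lipschitz image of $G$ in $\R^m$, and that a random Lipschitz map $f$ attains these bounds if
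\be\label{trans}
\P\big(|f(p)-f(q)|\leq r\big)\ \leq\ c\,\phi_r^m(p-q).
\ee

A basic family of maps for which \eqref{trans} fails is
$$
S_g:\R^{2n}\to\R^n,\qquad S_g(x,y)=x-gy\qquad (g\in O(n)).
$$
Because $g$ preserves lengths, \eqref{trans} holds only with exponent $n-1$. The missing dimension is recovered if $g$ may also dilate. For this reason the lower bound $\hdd E+\hdd F-n$ for the dimension of generic intersections $E\cap(gF+z)$ holds without further restriction for similarities \cite{Kah,Mat84}, whereas for isometries Mattila \cite{Mat85} had to assume that one of the sets has dimension above $(n+1)/2$. Whether this assumption can be dropped is a long-standing question, see \cite[Chapter 7]{MatF}.

The translations $z$ for which $E$ meets $gF+z$ form the set $S_g(E\times F)$, so the first thing to ask is how large this set is. Mattila studied this in \cite{Mat22}. Write $s=\hdd E$ and $t=\hdd F$, with $s\leq t$. The best general bound that I know comes from estimates for spherical averages of Fourier transforms \cite{DZ,Mat87,Wol}, and is
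\be\label{known}
\hdd(E+gF)\ \geq\ \min\Big\{n,\ t+\max\big\{\min\{s,\tfrac{n-1}2\},\tfrac{n-1}n s\big\}\Big\}
\ee
for almost all $g$. This is the expected value $\min\{s+t,n\}$ if $s\leq(n-1)/2$ or $t\geq(n+1)/2$, but it is only $n-\frac12$ when $s=t=n/2$.

We will show in Section \ref{sec3} that for every $n\geq2$ and almost all $g\in O(n)$
\be\label{res1}
\hdd(E+gF)\ \geq\ \min\{\hdd E+\hdd F,\,n\},
\ee
and, for compact sets,
\be\label{res2}
\lbd(E+gF)=\lbd^n(E\times F),\qquad \ubd(E+gF)=\ubd^n(E\times F).
\ee
Thus, as far as these dimensions of sums are concerned, no dilation is needed. For a compact $G\subset\R^{2n}$ that is not a product, the box dimensions of $S_gG$ can be smaller than the $n$-profiles, and we determine them using a different capacity. Packing dimensions are treated in Section \ref{sec4}. We obtain Mattila's intersection formula only in a discretised form, Corollary \ref{inter}. In particular, we do not prove that $E+gF$ has positive measure when $s+t>n$.

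Everything rests on Theorem \ref{main}, which says that a typical $S_g$ can compress a measure only if the measure concentrates near graphs of isometries. This is in the spirit of a conjecture of Du \cite{Du}, that failures of restricted projection theorems are witnessed by subspaces. For $n=2$ the rigid motions taking $y$ to $x$ form a line in $\R^3$, as in the work of Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}. In that case Theorem \ref{main} is essentially the Kakeya theorem of Wang and Zahl \cite{WZ}, and I claim no novelty for it. The new content is the case $n\geq3$, where the lines are replaced by flats of codimension $n$, compare \cite{BS}. We use the three-dimensional theorem twice, once in slices of the space of rigid motions and once in slices of the space of rotations.

\section{Plates and images of measures}\label{sec2}

Throughout $n\geq2$, and $\theta$ is the Haar probability measure on $SO(n)$. We write $|X|$ for the Lebesgue measure of a set $X$, $X^{(r)}$ for its open $r$-neighbourhood, $N_r(X)$ for the least number of sets of diameter $r$ that cover it, and $\|\mu\|$ for the total mass of a measure. Balls $B(p,b)$ are closed. Constants implied by $\lesssim$ may depend on $n$ and on fixed parameters, but not on $r$. In this section neither they nor the meaning of `small $r$' depend on the measures or sets under discussion. All sets that we integrate over are analytic, hence measurable.

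\subsection{Plates and Cayley coordinates}

For $h\in O(n)$ let $L_h=\{(hy,y):y\in\R^n\}$. For $0<a\leq b$, an {\em $(a,b)$-plate} is a set
$$
U=\{q\in B(p,b):\dist(q-p,L_h)\leq a\},\qquad\mbox{where } p\in\R^{2n},\ \det h=(-1)^{n-1}.
$$
Balls are plates with $a=b$. If $g\in SO(n)$ then the condition on $\det h$ forces $g^{-1}h$ to have eigenvalue 1, so $S_gL_h$ lies in a hyperplane. Hence
\be\label{plateim}
N_r(S_gU)\ \lesssim\ ab^{n-1}r^{-n}\qquad(g\in SO(n),\ r\leq a\leq b).
\ee
We call a Borel measure $\mu$ on the unit ball of $\R^{2n}$ {\em $r$-admissible} if
\be\label{adm}
\mu(U)\ \leq\ ab^{n-1}\quad\mbox{for every $(a,b)$-plate $U$ with } r\leq a\leq b.
\ee
We call an exponent $\gamma>0$ {\em valid} if there is $\eta>0$ such that, for all small $r$ and all $r$-admissible $\mu$,
\be\label{valid}
(\mu\times\theta)\Big\{(p,g):\ \mu\{q:|S_g(q-p)|\leq r\}>r^{n-\gamma}\Big\}\ \leq\ r^\eta\|\mu\|.
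\ee
The exponent $n$ is valid since $\|\mu\|\leq1$, and any exponent larger than a valid one is valid. Our aim is to prove that all $\gamma>0$ are valid.

Let $\sk$ be the space of skew-symmetric $n\times n$ matrices with the norm $|M|^2=\sum_{i<j}M_{ij}^2$, which dominates the operator norm. Let $\sk(b)$ be its ball of radius $b$ about 0, and fix
$$k=\binom{n-1}2,\qquad R=k+4.$$
The Cayley map $M\mapsto g_M=(I+M)^{-1}(I-M)$ is a diffeomorphism of $\sk$ onto a dense open subset of $SO(n)$. For $q=(x,y)$ put $u=u(q)=x-y$ and $v=v(q)=x+y$, and define
$$
\pi_Mq\ =\ u+Mv\ =\ (I+M)S_{g_M}q.
$$
Then $|S_{g_M}q|\leq|\pi_Mq|\leq(1+|M|)|S_{g_M}q|$. We will use the bilinear form
$$
\langle q,q'\rangle\ =\ u\cdot v'+u'\cdot v\ =\ 2(x\cdot x'-y\cdot y').
$$
For a unit vector $v$, the map $M\mapsto Mv$ has a $k$-dimensional kernel $\sk_v$, and it maps $\sk_v^\perp$ isometrically onto $v^\perp$. If $e\in\R^{2n}$ is a unit vector and $M\in\sk(R)$, then $\pi_Me$ can be small only if $|v(e)|\gtrsim1$. Therefore
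\be\label{onevec}
\big|\{M\in\sk(R):|\pi_Me|\leq s\}\big|\ \lesssim\ s^{n-1}\qquad(|e|=1,\ s>0).
\ee

The letter $J$ always denotes a matrix $e_1e_2^T-e_2e_1^T\in\sk$ with $e_1,e_2$ orthonormal. The span of $e_1,e_2$ is the {\em plane} of $J$, and $P_J$ and $P_J^\perp$ are the projections onto this plane and its orthogonal complement. Thus $J$ is $P_J$ followed by a quarter turn. A {\em random} $J$ comes from a uniformly distributed orthonormal pair. By \cite[Lemma 3.11]{MatG},
\be\label{randJ}
\P(|P_J^\perp\xi|\leq s)\lesssim\phi_s^{n-2}(\xi),\qquad \P(|J\xi|\leq s)\lesssim\phi_s^2(\xi)\qquad(\xi\in\R^n).
\ee
We also need the Remez inequality \cite{BG}: a non-zero polynomial $f$ of degree at most $j$ on a fixed ball satisfies
\be\label{remez}
\big|\{|f|\leq s\}\big|\ \lesssim\ (s/\sup|f|)^{1/j}.
\ee
By homogeneity this also holds, with $j=2$, for quadratic forms on a unit sphere.

\subsection{Kakeya and Nikodym estimates}

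A $\delta$-tube is the $\delta$-neighbourhood of a unit segment. The following is \cite[Theorem 1.2]{WZ}.

\begin{theo}[Wang and Zahl]\label{wz}
For each $\ep>0$ there is $K>1$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of $\delta$-tubes in the unit ball of $\R^3$ such that every $a\times b\times2$ rectangular box contains at most $100ab\delta^{-2}$ of them. If $Y(T)\subset T$ are measurable sets with $|Y(T)|\geq\lambda|T|$, then
$$\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\ \geq\ \delta^\ep\lambda^K\sum_{T\in\mathbb T}|T|.$$
\end{theo}

We need a version for measures, which follows by the usual random sampling. Identify $(w,z)\in\R^2\times\R^2$ with the segment $\{(t,w+tz):0\leq t\leq1\}$. An {\em $(a,b)$-bundle} with centre $(w_0,z_0)$ is a set $(w_0+\Omega)\times(z_0+\Omega)$, where $\Omega$ is a rectangle centred at 0 with half-sides $a\leq b$.

\begin{lem}\label{kak}
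For each $\ep>0$ there is $K$ such that the following holds for small $r$. Let $\sigma$ be a finite measure on $B(0,R_0)\subset\R^4$, with $R_0\geq1$ fixed, that gives mass at most $\Lambda ab$ to each $(a,b)$-bundle with $a\geq r$. Then for Borel $Z\subset\R^3$ and $0<\lambda\leq1$,
$$
\sigma\big\{(w,z):|\{t\in[0,1]:(t,w+tz)\in Z\}|\geq\lambda\big\}\ \leq\ r^{-\ep}\lambda^{-K}\Lambda\,|Z^{(r)}|.
$$
\end{lem}

\begin{proof}
We may assume that $\sigma$ is non-zero and is carried by the set on the left. Sample $N=\lceil r^{\ep/2-2}\|\sigma\|/\Lambda\rceil$ segments independently with law $\sigma/\|\sigma\|$. About each sample take test bundles, with $a\leq b\leq8R_0$ of the form $2^ir$, $i\geq0$, and with $O(b/a)$ equally spaced orientations for each size. Let $c>0$ be a small constant. Call a sample {\em crowded} if one of its test bundles contains at least $j=\lceil cab/r^2\rceil$ other samples.

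A test bundle contains on average at most $r^{\ep/2}ab/r^2$ other samples, so it contains $j$ of them with probability at most $(3r^{\ep/2}/c)^j$. Since $b/a\leq j/c$, a sample is crowded with probability $\lesssim r^{\ep/2}\log^2(1/r)$. So for some outcome at least $N/2$ samples are not crowded, and we keep these. If an $(a,b)$-bundle with $a\geq r$ contains a kept segment, then its part in $B(0,R_0)$ lies in a test bundle of that segment with sides $O(a)$ and $O(b)$. It therefore contains at most $1+O(cab/r^2)$ kept segments.

Apply the map $(t,\xi)\mapsto\frac12(t-\frac12,\xi/(10R_0))$, extend the kept segments symmetrically to unit length, and thicken them to $\delta$-tubes with $\delta=r/(20R_0)$. Let $X$ be the preimage of an $a'\times b'\times2$ box that contains one of the tubes, and let $\Omega_0=\{\xi:(0,\xi)\in X-X\}$. This symmetric convex set contains a disc of radius $r$. As $X-X$ contains a cone of height 1 over it, $|\Omega_0|\lesssim a'b'$. Any two segments in $X$ satisfy $w-w'\in\Omega_0$ and $z-z'\in2\Omega_0$, so these segments lie in an $(a,b)$-bundle with $a\geq r$ and $ab\lesssim a'b'$. For small $c$ the hypothesis of Theorem \ref{wz} follows.

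The image of $Z^{(r)}$ fills a proportion $\gtrsim\lambda$ of each tube. Theorem \ref{wz} with exponent $\ep/4$ gives $|Z^{(r)}|\gtrsim r^{\ep/4}\lambda^KNr^2\geq r^{3\ep/4}\lambda^K\|\sigma\|/\Lambda$.
\end{proof}

The next lemma says that, given a small subset of $\sk$, most matrices $M$ have the property that {\em none} of the flats $M+\sk_v$ lies almost entirely in that subset. That Kakeya estimates yield Nikodym estimates is well known, see \cite{Tao}.

\begin{lem}\label{nik}
Let $\ep>0$ and let $r$ be small. Every measurable $\cE\subset\sk(R)$ lies in an open set $\widetilde\cE$ with $|\widetilde\cE|\leq r^{-\ep}|\cE^{(r)}|$ such that, for all $M\in\sk(3)\setminus\widetilde\cE$ and all unit vectors $v$,
\be\label{nikeq}
\big|\{M'\in\sk(R)\setminus\cE:|(M'-M)v|\leq r\}\big|\ \gtrsim\ r^{n-1}.
\ee
\end{lem}

\begin{proof}
If $n=2$ take $\widetilde\cE=\cE^{(r)}$. Let $n\geq3$, $\lambda=1/(4k)$ and $\ep'=\ep/(2k)$.

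For an open subset $Z$ of a ball of fixed radius in $\R^3$, let $Z^\dagger$ be the set of initial points of unit segments that meet $Z$ in length greater than $\lambda$. We claim that
\be\label{nik3}
|Z^\dagger|\ \lesssim\ r^{-\ep'}|Z^{(r)}|.
\ee
By symmetry we need only consider segments whose direction has first coordinate at least $\frac12$. Take a maximal $r$-separated set of their initial points in a plane $\{x_1=\mbox{const}\}$, and give mass $r^2$ to one segment from each point. Writing the segments as graphs over the $x_1$-axis, we get a measure to which Lemma \ref{kak} applies with $\Lambda\lesssim1$. So the initial points in this plane have area $\lesssim r^{-\ep'}|Z^{(r)}|$, and \eqref{nik3} follows on integrating in $x_1$.

For a unit vector $v$ let $X_v=tJ$, where $t$ is uniform on $[0,1]$ and $J$ comes from an independent uniform orthonormal pair in $v^\perp$. For an open subset $\mathcal A$ of a fixed ball in $\sk$ define the open set
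$$\mathcal A^*=\{M:\P(M+X_v\in\mathcal A)>2\lambda\mbox{ for some }v\}.$$
Let $W$ be a uniformly random 3-dimensional subspace of $\R^n$. The matrices in $\sk$ that vanish on $W^\perp$ form a 3-dimensional space. Apply the operation $\dagger$ to $\mathcal A$ within each translate of this space, and call the union of the results $\mathcal A_W$. By \eqref{nik3} and Fubini's theorem, $|\mathcal A_W|\lesssim r^{-\ep'}|\mathcal A^{(r)}|$. For each $v$, $W\cap v^\perp$ is a uniformly random plane in $v^\perp$, so each $M\in\mathcal A^*$ lies in $\mathcal A_W$ with probability at least $\lambda$. Hence $|\mathcal A^*|\lesssim r^{-\ep'}|\mathcal A^{(r)}|$. Since $(\mathcal A^*)^{(r)}\subset(\mathcal A^{(r)})^*$ and $|\mathcal A^{(2r)}|\lesssim|\mathcal A^{(r)}|$, the same bound holds for $|(\mathcal A^*)^{(r)}|$.

Put $\mathcal A_0=\cE^{(r)}$, $\mathcal A_{j+1}=\mathcal A_j^*$ and $\widetilde\cE=\mathcal A_0\cup\mathcal A_k$. This set has the required measure. Let $M\in\sk(3)\setminus\widetilde\cE$, and let $\Sigma$ be the sum of $k$ independent copies of $X_v$. Adding them one at a time gives
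$$\P(M+\Sigma\in\mathcal A_0)\ \leq\ 2k\lambda\ =\ \tfrac12.$$
A non-zero linear functional on $\sk_v$ almost surely does not vanish at $J$, so the $k$ copies of $J$ almost surely form a basis of $\sk_v$. Thus $\Sigma$ has a density on $\sk_v$, which up to isometry does not depend on $v$. Consequently the $X\in\sk_v$ with $|X|\leq k$ and $M+X\notin\mathcal A_0$ have $k$-dimensional measure $\gtrsim1$. For such $X$, and $Y\in\sk_v^\perp$ with $|Y|<r$, the matrix $M'=M+X+Y$ belongs to the set in \eqref{nikeq}.
\end{proof}

\subsection{The fibres through a typical point}

Let $0<\gamma\leq n$ and $\ep>0$, and let $\mu$ be $r$-admissible. For $p\in B(0,1)$ let $\cE_p$ be the set of $M\in\sk(R)$ that do {\em not} satisfy
\be\label{fib}
\mu\{q\in B(p,b):|\pi_M(q-p)|\leq s\}\ \leq\ r^{-2\ep}s^{n-\gamma}b^\gamma\quad\mbox{for all } s,b\geq r.
\ee

\begin{lem}\label{typical}
If $\gamma+\ep$ is valid then there is $0<\eta\leq\ep$ such that, for small $r$, we have $|\cE_p^{(r)}|\leq r^\eta$ for all $p$ outside a set of $\mu$-measure at most $r^\eta\|\mu\|$.
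\end{lem}

\begin{proof}
Write $m_{s,b}(p,M)$ for the left-hand side of \eqref{fib}, and first fix $s,b\in[r,16]$. If $s/b>r^{\ep/n}$ then $m_{s,b}\leq b^n\leq r^{-\ep}s^{n-\gamma}b^\gamma$. Otherwise cover the unit ball by balls $B(p_j,b)$ whose doubles have bounded overlap. Mapping $B(p_j,2b)$ homothetically onto the unit ball takes $(2b)^{-n}\mu|_{B(p_j,2b)}$ to an $s/(2b)$-admissible measure. Applying \eqref{valid} to each of these measures, with exponent $\gamma+\ep$, gives
\be\label{fib2}
m_{s,b}(p,M)\ \lesssim\ r^{-\ep}s^{n-\gamma}b^\gamma
\ee
for all $(p,M)$ with $M\in\sk(R+1)$, apart from a set of measure at most $r^{3\eta}\|\mu\|$, for some $0<\eta\leq\ep$.

So outside a set of measure $r^{2\eta}\|\mu\|$, inequality \eqref{fib2} holds for all dyadic $s,b\in[r,16]$. It then holds for all $s,b\geq r$, since it is trivial for $s\geq b$ and $m_{s,b}=m_{s,2}$ for $b\geq2$. As $m_{s,b}(p,M')\leq m_{4s,b}(p,M)$ when $|M'-M|<r$, such pairs $(p,M)$ have $M\notin\cE_p^{(r)}$ if $r$ is small. Markov's inequality finishes the proof.
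\end{proof}

Given $M$ and $J$, write $M_t=M+tJ$. Then
\be\label{pencil}
\pi_{M_t}q\ =\ P_J^\perp\pi_Mq+\big(P_J\pi_Mq+tJv(q)\big).
\ee
So the points $q$ with a given value of $P_J^\perp\pi_Mq$ determine a family of segments in a three-dimensional space. The next definition describes what is seen from a typical segment in an overfull bundle. We call $(M,J)$ {\em rich at $p$} if there are $a\geq r$ and a unit vector $e$ in the plane of $J$ such that
\be\label{rich}
\mu\big\{p+d:\ |\pi_{M_t}d|\leq a,\ |P_J^\perp\pi_{M_t}d|\leq r,\ |e\cdot Jv(d)|\leq a\big\}\ \geq\ r^{n-2-\gamma+4\ep}a^2
\ee
for a set of $t\in[0,1]$ of measure at least $\frac12$.

The following proposition is the main step. If many pairs are rich, then many pairs of vectors in the fibres through $p$ are nearly orthogonal for $\langle\cdot,\cdot\rangle$. Lemma \ref{nik} shows that there are so few of these vectors that a large proportion must lie in one plate, which \eqref{adm} forbids.

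\begin{prop}\label{key}
Let $0<\gamma\leq n$. There is $\ep_0=\ep_0(n,\gamma)>0$ such that the following holds for $0<\eta\leq\ep\leq\ep_0$ and small $r$. If $|\cE_p^{(r)}|\leq r^\eta$, and $M$ is uniform on $\sk(2)$ and independent of the random $J$, then
$$\P\big((M,J)\mbox{ is rich at }p\big)\ \leq\ r^{\eta/4}.$$
\end{prop}

\begin{proof}
Suppose not. Translate so that $p=0$. Then $\mu$ is carried by $B(0,2)$, where $|v|\leq3$. We write $A\lessapprox A'$ if $A\leq r^{-C\ep}A'$ for small $r$, with $C$ depending only on $n$ and $\gamma$. Put
$$\kappa=\min\{\gamma,1\},\qquad\rho=r^{1-8\ep/\kappa},\qquad\tau=r^{32n\ep/\kappa^2}.$$
Thus $\rho\lessapprox r$ and $\tau\gtrapprox1$, and $\rho\leq\tau$ if $\ep_0$ is small. Let $\cE=\cE_p$, and let $\widetilde\cE$ be given by Lemma \ref{nik}, with $|\widetilde\cE|\leq r^{\eta/2}$.

\medskip
\noindent{\it Step 1: removing intermediate scales.}
Call $(M',J)$, with $M'\in\sk(3)$, {\em regular} if $M'\notin\widetilde\cE$ and
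\begin{align}
\mu\{d:|\pi_{M'}d|\leq a,\ |P_J^\perp\pi_{M'}d|\leq r\}&<r^{n-2-\gamma+4\ep}a^2\quad\mbox{for all }a\geq\rho,\label{reg1}\\
\mu\{d:|\pi_{M'}d|\leq\rho,\ |Jv(d)|\leq\tau\}&\leq\tfrac12r^{n-\gamma+4\ep}.\label{reg2}
\end{align}
Fix $M'\in\sk(3)\setminus\widetilde\cE$ and average over $J$. By \eqref{randJ} and \eqref{fib}, the mean of the left-hand side of \eqref{reg1} is
$$
\lesssim\sum_{s=2^ir\leq2a}\Big(\frac rs\Big)^{n-2}r^{-2\ep}s^{n-\gamma}
\ \lesssim\ r^{n-2-\gamma-2\ep}a^2\Big(\frac ra\Big)^\kappa\ \leq\ r^{n-2-\gamma+6\ep}a^2,
$$
the sum being over $i\geq0$. In \eqref{reg2}, the vectors with $|v|\leq\tau^{1/2}$ have $|d|\leq3\tau^{1/2}$, while each of the others has $|Jv|\leq\tau$ with probability $\lesssim\tau$. So by \eqref{fib} the mean of the left-hand side of \eqref{reg2} is
$$\lesssim\ r^{-2\ep}\rho^{n-\gamma}(\tau^{\gamma/2}+\tau)\ \lesssim\ r^{n-\gamma+6\ep}.$$
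Apply Markov's inequality, in the case of \eqref{reg1} to $O(\log(1/r))$ dyadic values of $a$. This shows that $(M',J)$ is irregular with probability at most $r^\ep$.

It follows that for each $t\in[0,1]$ the pair $(M_t,J)$ is irregular with probability $\lesssim r^{\eta/2}$. Hence, with probability at least $\frac12r^{\eta/4}$, the pair $(M,J)$ is rich and $(M_t,J)$ is regular for all $t$ outside a set of measure $\frac14$. For such a pair there is a set $I\subset[0,1]$ with $|I|\geq\frac14$ on which \eqref{rich} and regularity both hold. By \eqref{reg1}, the number $a$ in \eqref{rich} is less than $\rho$. By \eqref{reg2}, the sets
$$
T_t=\{d\in B(0,2):|\pi_{M_t}d|\leq\rho,\ |Jv(d)|\geq\tau,\ |e\cdot Jv(d)|\leq\rho\}
$$
therefore satisfy
\be\label{Tt}
\mu(T_t)\ \gtrapprox\ r^{n-\gamma}\qquad(t\in I).
\ee
Let $d\in T_t$ and $d'\in T_{t'}$, with coordinates $(u,v)$ and $(u',v')$. Then $u=-M_tv+O(\rho)$ and $u'=-M_{t'}v'+O(\rho)$, so by skew-symmetry
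$$\langle d,d'\rangle=(t'-t)\,Jv\cdot v'+O(\rho).$$
Now $|Jv\cdot v'|$ is the area of the parallelogram spanned by $Jv$ and $Jv'$, and both vectors lie within $\rho$ of the line perpendicular to $e$ in the plane of $J$. Thus, for an absolute constant $C_0$,
\be\label{orth}
|\langle d,d'\rangle|\ \leq\ C_0\rho.
\ee

\noindent{\it Step 2: the union of the fibres is small.}
The compact set
$$
D=\{d\in B(0,2):|v(d)|\geq\tau,\ |\pi_{M'}d|\leq\rho\mbox{ for some }M'\in\sk(3)\setminus\widetilde\cE\}
$$
does not depend on $(M,J)$, and it contains all the sets in \eqref{Tt}. For compact $Y\subset D$ let
$$H(Y)=\{M'\in\sk(R):|\pi_{M'}d|\leq4\rho\mbox{ for some }d\in Y\}.$$
By \eqref{nikeq}, for each $d\in D$ the matrices $M'\in\sk(R)\setminus\cE$ with $|\pi_{M'}d|\leq4\rho$ have measure $\gtrsim r^{n-1}$. Fubini's theorem and \eqref{fib} give
$$
r^{n-1}\mu(Y)\ \lesssim\ \int_{H(Y)\setminus\cE}\mu\{d:|\pi_{M'}d|\leq4\rho\}\,dM'\ \lessapprox\ r^{n-\gamma}|H(Y)|.
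$$
So the measure $\nu=r^{\gamma-1}\mu|_D$ satisfies
\be\label{nuH}
\nu(Y)\ \lessapprox\ |H(Y)|,\qquad\mbox{and in particular}\quad\|\nu\|\lessapprox1.
\ee
We deduce that for every subspace $V\subset\R^{2n}$ of dimension at most $n-1$
\be\label{noncon}
\nu\{d:\dist(d,V)\leq s\}\ \lessapprox\ s\qquad(s\geq\rho).
\ee
This is trivial if $s\geq\tau/4$. Otherwise let $Y$ be the part of $D$ in question. Points of $D$ have norm at least $\tau/2$, so each $M'\in H(Y)$ has $|\pi_{M'}e'|\lesssim s/\tau$ for some $e'$ in a fixed $(s/\tau)$-net of the unit sphere of $V$. The net has $\lesssim(s/\tau)^{2-n}$ points, so $|H(Y)|\lesssim s/\tau$ by \eqref{onevec}.

\medskip
\noindent{\it Step 3: many pairs in $D$ are nearly orthogonal.}
Let $\Gamma$ be the set of $(d,d')\in D\times D$ satisfying \eqref{orth}. Choose $t,t'$ uniformly and independently in $[0,1]$, and let $\psi(d,d')$ be the probability, over $M,J,t,t'$, that
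$$
|\pi_{M_t}d|\leq\rho,\qquad|\pi_{M_{t'}}d'|\leq\rho,\qquad|Jv'|\geq\tau,\qquad|t'-t|\geq\tfrac1{16}.
$$
If $|I|\geq\frac14$ then the pairs in $I\times I$ with $|t'-t|\geq\frac1{16}$ have measure at least $\frac1{32}$. So Step 1 gives
\be\label{lowpair}
\int_\Gamma\psi\,d(\mu\times\mu)\ \gtrapprox\ r^{2(n-\gamma)}.
\ee

To bound $\psi$ from above, put $M'=M_t$ and $s=t'-t$. Up to a constant factor we may treat $M'$, $J$ and $s$ as independent, with $M'$ uniform on $\sk(3)$ and $s$ uniform on $[-1,1]$. By \eqref{onevec}, $|\pi_{M'}d|\leq\rho$ with probability $\lesssim(\rho/\tau)^{n-1}$. Given $M'$, the vector $sJv'$ must have length at least $\tau/16$ and lie within $\rho$ of $-\pi_{M'}d'$. Its direction is uniform on the unit sphere of $v'^\perp$, independently of $s$ and $|Jv'|$, and this contributes a factor $\lesssim(\rho/\tau)^{n-2}$. The condition on its length confines $s$ to a set of measure $\lesssim\rho/\tau$. Thus $\psi\lessapprox r^{2(n-1)}$ on $D\times D$, and \eqref{lowpair} yields
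\be\label{dense}
(\nu\times\nu)(\Gamma)\ \gtrapprox\ 1.
\ee

\noindent{\it Step 4: finding a subspace.}
Let $\Gamma_d=\{d':(d,d')\in\Gamma\}$. By \eqref{nuH} and \eqref{dense} there is $C_1=C_1(n,\gamma)$ such that the $d$ with $\nu(\Gamma_d)\geq r^{C_1\ep}$ have $\nu$-measure $\gtrapprox1$. Choose $s=r^{C_2\ep}$, with $C_2=C_2(n,\gamma)$, so that the left-hand side of \eqref{noncon} is at most $\frac12r^{C_1\ep}$; note that $s\geq\rho$ if $\ep_0$ is small. Call $(d_1,\dots,d_n)$ {\em spread} if each $d_i$ is at distance greater than $s$ from the span of its predecessors. For each such $d$, choosing the $d_i$ in turn shows that the spread tuples in $\Gamma_d^n$ have $\nu^n$-measure $\gtrapprox1$. By Fubini's theorem, some spread tuple satisfies
$$\nu\{d:|\langle d,d_i\rangle|\leq C_0\rho\mbox{ for }1\leq i\leq n\}\ \gtrapprox\ 1.$$
Let $V$ be the $n$-dimensional subspace on which all the $\langle\cdot,d_i\rangle$ vanish. The vectors $d$ just counted lie within distance $O(\rho s^{-n})\lessapprox r$ of $V$. So there is a compact set $Y\subset D$ with
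\be\label{Y}
\nu(Y)\gtrapprox1,\qquad|H(Y)|\gtrapprox1,\qquad\max_{d\in Y}\dist(d,V)\lessapprox r,
\ee
the second inequality coming from \eqref{nuH}.

\medskip
\noindent{\it Step 5: the subspace gives a plate.}
By \eqref{Y} there is $s_1$, with $r\leq s_1\lessapprox r$, such that each $M'\in H(Y)$ has $|\pi_{M'}e'|\leq s_1$ for some unit vector $e'\in V$. Let $Q(x,y)=|x|^2-|y|^2=u\cdot v$. Since $Q(e')=\pi_{M'}e'\cdot v(e')$, these vectors satisfy $|Q(e')|\leq2s_1$. Let $\omega$ be the maximum of $|Q|$ on the unit sphere of $V$. If $\omega>0$ then, by \eqref{remez}, the part of this sphere where $|Q|\leq2s_1$ has an $s_1$-net with $\lesssim s_1^{1-n}(s_1/\omega)^{1/2}$ points. Then \eqref{onevec} gives $|H(Y)|\lesssim(s_1/\omega)^{1/2}$. So $\omega\lessapprox r$ in all cases.

It follows that $V$ is the graph $x=Ay$ of a matrix whose singular values are $1+O(\omega)$. By polar decomposition, $A$ is within $O(\omega)$ of some $h\in O(n)$. Hence the polynomial
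$$f_h(M')=\det\big((I+M')h-(I-M')\big)=\det(I+M')\det(h-g_{M'})$$
satisfies $|f_h|\lessapprox r$ on $H(Y)$.

Suppose that $\det h=(-1)^n$. Then $-h\in SO(n)$ is a limit of matrices $g_{M'}$, so $f_h$ is not identically zero. By compactness, $\sup_{\sk(R)}|f_h|\gtrsim1$ uniformly in such $h$. Now \eqref{remez} gives $|H(Y)|\lessapprox r^{1/n}$, which contradicts \eqref{Y} if $\ep_0$ is small.

Thus $\det h=(-1)^{n-1}$, and $Y$ lies in an $(a,2)$-plate with $r\leq a\lessapprox r$. By \eqref{Y} and \eqref{adm},
$$r^{1-\gamma}\ \lessapprox\ \mu(Y)\ \lessapprox\ r.$$
This is impossible if $\ep_0$ is small in terms of $n$ and $\gamma$.
\end{proof}

\subsection{The main estimate}

We now combine these results. The greedy removal of overfull bundles is a standard device in work on the Kakeya problem, as is arguing from an extremal exponent; see \cite{WZ}.

\begin{theo}\label{main}
Let $n\geq2$. For every $\gamma>0$ there is $\eta>0$ such that \eqref{valid} holds for all small $r$ and all $r$-admissible measures $\mu$.
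\end{theo}

\begin{proof}
Let $\gamma$ now denote the infimum of the valid exponents, and suppose that $\gamma>0$. Take $0<\ep<\min\{\gamma,\ep_0(n,\gamma)\}$. We show that $\gamma-\ep$ is valid, which is a contradiction. Let $\mu$ be $r$-admissible, and call $(p,M)$ {\em heavy} if $\mu\{q:|\pi_M(q-p)|\leq2r\}>r^{n-\gamma+\ep}$.

Fix $M\in\sk(2)$ and $J$, and let
$$Z=\big\{(t,\xi)\in[0,1]\times\R^n:\mu\{q:|\pi_{M_t}q-\xi|\leq2r\}>r^{n-\gamma+\ep}\big\}.$$
Points of $Z^{(2r)}$ satisfy the same inequality with $7r$ in place of $2r$. Integrating in $\xi$ and $t$ gives $|Z^{(2r)}|\lesssim r^{\gamma-\ep}\|\mu\|$. Partition $P_J^\perp\R^n$ into cubes $\Delta$ of diameter $r$; for $n=2$ there is a single one-point cube. Let $Z_\Delta$ be the closure of
$$\{(t,P_J\xi):(t,\xi)\in Z,\ P_J^\perp\xi\in\Delta\},$$
regarded as a subset of $\R^3$. The sets $Z_\Delta^{(r)}\times\Delta$ are disjoint subsets of $Z^{(2r)}$, so
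\be\label{Zsum}
\sum_\Delta|Z_\Delta^{(r)}|\ \lesssim\ r^{2-n+\gamma-\ep}\|\mu\|.
\ee

Following \eqref{pencil}, give each $q$ the segment $(w,z)=(P_J\pi_Mq,Jv(q))$. Put $\Lambda=r^{n-2-\gamma+3\ep}$. In each slice $\{q:P_J^\perp\pi_Mq\in\Delta\}$ we proceed as follows. If the remaining points whose segments lie in some $(a,b)$-bundle, $a\geq r$, have mass greater than $\Lambda ab$, remove them and call them a {\em piece}. This stops after finitely many steps. Lemma \ref{kak} applies to what is left of each slice. Take $\lambda=r^{\ep/(2K)}$ and use \eqref{Zsum}. The points $p$ that lie in no piece, and for which $(p,M_t)$ is heavy on a set of $t$ of measure at least $\lambda$, then have total mass
$$\lesssim\ r^{-\ep}\lambda^{-K}\Lambda\,r^{2-n+\gamma-\ep}\|\mu\|\ =\ r^{\ep/2}\|\mu\|.$$

Now consider a piece, belonging to an $(a,b)$-bundle with rectangle $\Omega$. For each $t\in[0,1]$, its points $w+tz$ lie in a translate of $2\Omega$, which we divide into $O(b/a)$ cells of diameter at most $a$. At least three quarters of the mass of the piece goes into cells that each receive mass $\gtrsim\Lambda a^2$. So, for $p$ in a subset of at least half the mass of the piece, $p$ goes into such a cell for a set of $t$ of measure at least $\frac12$. Let $e$ be a unit vector along the short side of $\Omega$. If $q$ lies in the same piece and goes into the same cell as $p$, then $d=q-p$ satisfies
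$$|\pi_{M_t}d|\leq2a,\qquad|P_J^\perp\pi_{M_t}d|\leq r,\qquad|e\cdot Jv(d)|\leq2a.$$
Thus for small $r$ the pair $(M,J)$ is rich at these points $p$, with $2a$ in place of $a$. Altogether,
$$
\int_0^1\mu\{p:(p,M_t)\mbox{ is heavy}\}\,dt\ \lesssim\ (\lambda+r^{\ep/2})\|\mu\|+\mu\{p:(M,J)\mbox{ is rich at }p\}.
$$

Average this over $M\in\sk(2)$ and $J$. Since $\gamma+\ep$ is valid, Lemma \ref{typical} and Proposition \ref{key} bound the mean of the last term by $2r^{\eta/4}\|\mu\|$. As $\sk(2)+tJ\supset\sk(1)$, the heavy pairs $(p,M)$ with $M\in\sk(1)$ have measure at most $r^{\eta'}\|\mu\|$, for some $\eta'>0$ independent of $\mu$. If $M\in\sk(1)$ and $(p,M)$ is not heavy, then $\mu\{q:|S_{g_M}(q-p)|\leq r\}\leq r^{n-\gamma+\ep}$.

Finally, $SO(n)$ is covered by finitely many sets $\{g_Mg_i:M\in\sk(1)\}$. We have $S_{g_Mg_i}(x,y)=S_{g_M}(x,g_iy)$, and the maps $(x,y)\mapsto(x,g_iy)$ preserve admissibility. Hence $\gamma-\ep$ is valid.
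\end{proof}

\section{Hausdorff and box-counting dimensions}\label{sec3}

From now on sets are non-empty, and constants may depend on the sets and measures in a statement. By scaling, we may assume that compact subsets of $\R^{2n}$ lie in the unit ball. A statement about $S_g(E\times F)$ for almost all $g\in SO(n)$ gives the same statement about $E+gF$ for almost all $g\in O(n)$, on replacing $F$ by $-F$ and by a mirror image of $-F$.

\subsection{Hausdorff dimensions of sums}

For product measures it is enough to check \eqref{adm} on balls. Write $\alpha^*(b)=\sup_x\alpha(B(x,b))$.

\begin{lem}\label{prod}
Let $\alpha,\beta$ be measures on $\R^n$ with $\alpha^*(b)\beta^*(b)\leq\Lambda b^n$ for all $b\geq r$. Then $(\alpha\times\beta)(U)\lesssim\Lambda ab^{n-1}$ for every $(a,b)$-plate $U$ with $a\geq r$.
\end{lem}

\begin{proof}
For $(x,y)\in U$, each coordinate lies in a fixed ball of radius $b$ and confines the other to a ball of radius $2a$. So $(\alpha\times\beta)(U)$ is at most $\alpha^*(2a)\beta^*(b)$ and at most $\alpha^*(b)\beta^*(2a)$. The geometric mean of these is at most $\Lambda(2ab)^{n/2}$, and $(ab)^{n/2}\leq ab^{n-1}$ since $n\geq2$.
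\end{proof}

\begin{theo}\label{haus}
Let $E,F\subset\R^n$ be Borel sets. Then for almost all $g\in O(n)$
$$\hdd(E+gF)\ \geq\ \min\{\hdd E+\hdd F,\,n\}.$$
Equality holds for almost all $g$ if $\hdd F=\pkd F$.
\end{theo}

\begin{proof}
By Frostman's lemma there are compactly supported probability measures $\alpha$ on $E$ and $\beta$ on $F$ with $\alpha^*(b)\beta^*(b)\lesssim b^s$ for all $b>0$, where $s\leq n$ is as close as we wish to the asserted bound. Let $\mu=\alpha\times\beta$. By Lemma \ref{prod}, a constant multiple of $r^{n-s}\mu$ is $r$-admissible. Let $\gamma>0$. By Theorem \ref{main} and the Borel--Cantelli lemma, for almost all $g$ and $\mu$-almost all $p$,
$$(S_g\mu)\big(B(S_gp,r)\big)\ \lesssim\ r^{s-\gamma}$$
for all small dyadic $r$. So $\hdd S_g(E\times F)\geq s-\gamma$. The last statement holds because $\hdd(E\times F)\leq\hdd E+\pkd F$, see \cite[Theorem 8.10]{MatG}.
\end{proof}

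The same estimate gives the intersection formula at each small scale, with an arbitrarily small power loss in the measure of the translations.

\begin{cor}\label{inter}
Let $E,F\subset\R^n$ be compact, with $\mathcal H^s(E)>0$, $\mathcal H^t(F)>0$ and $s+t\geq n$. There is $c>0$ such that for almost all $g\in SO(n)$, every $\ep>0$ and all sufficiently small dyadic $r$,
$$\big|\big\{z\in\R^n:N_r\big(E^{(2r)}\cap(gF+z)\big)\geq c\,r^{-(s+t-n)}\big\}\big|\ \geq\ r^\ep.$$
\end{cor}

\begin{proof}
Take probability measures on $E$ and $F$ with $\alpha^*(b)\lesssim b^s$ and $\beta^*(b)\lesssim b^t$. A constant multiple of $\mu=\alpha\times\beta$ is $r$-admissible for all $r$. So for almost all $g$ and all small dyadic $r$, at least half of $S_g\mu$ lies in mesh cubes of diameter $r$ and mass at most $r^{n-\ep/2}$. For a small constant $c'$, the cubes of mass below $c'r^n$ carry at most a quarter. Hence the cubes of mass at least $c'r^n$ have total volume $\gtrsim r^{\ep/2}$.

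For $z$ in such a cube, the pairs $(x,y)$ with $|x-gy-z|\leq r$ have $\mu$-measure at least $c'r^n$. Those for which $gy+z$ lies in a given set of diameter $r$ have measure $\lesssim r^{s+t}$, and the result follows.
\end{proof}

\subsection{Capacities and box-counting dimensions}

For a compact subset $G$ of the unit ball of $\R^{2n}$ we define the {\em plate capacity}
$$K_r(G)\ =\ r^{-n}\sup\{\|\mu\|:\mu\mbox{ is $r$-admissible and supported by }G\}.$$
It changes by a bounded factor when $r$ changes by a bounded factor. It plays the same part for the maps $S_g$ as $C^n_r$ does for orthogonal projections.

\begin{theo}\label{genbox}
For all $g\in SO(n)$,
$$\lbd S_gG\ \leq\ \varliminf_{r\to0}\frac{\log K_r(G)}{-\log r}\quad\mbox{and}\quad\ubd S_gG\ \leq\ \varlimsup_{r\to0}\frac{\log K_r(G)}{-\log r},$$
with equality in both for almost all $g$.
\end{theo}

\begin{proof}
Take a maximal $r$-separated subset of $S_gG$, and place mass $cr^n$ at one preimage in $G$ of each of its points. By \eqref{plateim} this measure is $r$-admissible for a small constant $c$. So $N_r(S_gG)\lesssim K_r(G)$.

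Conversely, let $\gamma>0$ and take an $r$-admissible $\mu$ on $G$ with $\|\mu\|\geq\frac12r^nK_r(G)$. By Theorem \ref{main}, for $g$ outside a set of measure $2r^\eta$, the points $p$ with $(S_g\mu)(B(S_gp,r))\leq r^{n-\gamma}$ carry at least half of $\mu$. For these $g$ we get $N_r(S_gG)\geq\frac14r^\gamma K_r(G)$. Now apply the Borel--Cantelli lemma along dyadic $r$ and let $\gamma\to0$.
\end{proof}

For products, the two capacities have the same growth exponents.

\begin{theo}\label{box}
Let $E,F\subset\R^n$ be compact. Then for all $g\in O(n)$
$$\lbd(E+gF)\leq\lbd^n(E\times F)\quad\mbox{and}\quad\ubd(E+gF)\leq\ubd^n(E\times F),$$
with equality in both for almost all $g$.
\end{theo}

\begin{proof}
The inequalities are the bounds for Lipschitz images in \cite[Theorem 2.6]{Fal}. Write $C=C_r^n(E\times F)$. By Theorem \ref{genbox}, it is enough to show that $K_r(E\times F)\geq r^{2n/N}C$ for each positive integer $N$ and all small $r$.

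By \cite[Lemma 2.1]{Fal} there is a probability measure $\mu_0$ on $E\times F$ with $\int\phi_r^n(p-q)\,d\mu_0(q)=1/C$ for $\mu_0$-almost all $p$. Thus every ball of radius $b\geq r$ has $\mu_0$-measure $\lesssim(b/r)^n/C$. Let $\alpha$ and $\beta$ be the marginals of $\mu_0$.

Put $b_j=r^{j/N}$ for $0\leq j\leq N$, and let $\Delta_j(x)$ be the mesh cube of side $b_j$ that contains $x$. The points $x$ with $\alpha(\Delta_j(x))<r^{n+1}$ for some $j$ have $\alpha$-measure $\lesssim r$. Sort the other points into classes according to the powers of two $\alpha_j$ for which $\alpha_j\leq\alpha(\Delta_j(x))<2\alpha_j$, $0\leq j\leq N$. Do the same for $\beta$. There are classes $E'$ and $F'$ with
$$\ell:=\mu_0(E'\times F')\ \gtrsim\ (\log(1/r))^{-2N-2}.$$
The set $E'\times F'$ is covered by at most $1/(\alpha_j\beta_j)$ cubes of side $b_j$, so
$$\alpha_j\beta_j\ \lesssim\ \frac{(b_j/r)^n}{\ell C}.$$
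Rounding each radius $b\in[r,1]$ up to some $b_j$, we see that $\alpha|_{E'}$ and $\beta|_{F'}$ satisfy the hypothesis of Lemma \ref{prod} with $\Lambda\lesssim r^{-n-n/N}/(\ell C)$. Their product has mass at least $\ell^2$. Hence $K_r(E\times F)\gtrsim\ell^3r^{n/N}C$, as required.
\end{proof}

\section{Packing dimensions}\label{sec4}

For packing dimensions we use pointwise estimates. Let $\mu$ be a probability measure on the unit ball of $\R^{2n}$. For dyadic $r$, let $m_r(p,g)$ be the $S_g\mu$-measure of the dyadic cube of side $r$ that contains $S_gp$. For $\mu$-almost all $p$, the lower and upper limits of $\log m_r(p,g)/\log r$ are the lower and upper local dimensions of $S_g\mu$ at $S_gp$.

\begin{prop}\label{point}
Let $h\in SO(n)$ and $\ep>0$. For $(\mu\times\theta)$-almost all $(p,g)$ and all sufficiently small dyadic $r$,
\be\label{pt1}
m_r(p,g)\ \leq\ r^{-\ep}m_r(p,h).
\ee
If $\mu=\alpha\times\beta$ is a product of probability measures on $\R^n$, then also
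\be\label{pt2}
m_r(p,g)\ \leq\ r^{-\ep}\int\phi_r^n(p-q)\,d\mu(q).
\ee
\end{prop}

\begin{proof}
Suppose that $X$ is a Borel set and $\Phi>0$ is a number such that $cr^n\Phi^{-1}\mu|_X$ is $r$-admissible, with $c$ a constant. Apply Theorem \ref{main} at scale $r\sqrt n$. For $(p,g)\in X\times SO(n)$ outside a set of measure $r^\eta$, the cube containing $S_gp$ receives mass $\lesssim r^{-\ep/4}\Phi$ from $X$. Also, for each $g$, the cubes that receive less than a proportion $r^{\ep/4}$ of their mass from $X$ account for a part of $X$ of mass at most $r^{\ep/4}$. Thus
$$m_r(p,g)\ \lesssim\ r^{-\ep/2}\Phi$$
on $X\times SO(n)$, outside a set of measure $r^\eta+r^{\ep/4}$. We apply this to $(\log(1/r))^{O(1)}$ sets $X$ that cover all but mass $O(r)$, and then use the Borel--Cantelli lemma.

For \eqref{pt1} take $X=\{p:\Phi/2<m_r(p,h)\leq\Phi\}$ for dyadic $\Phi\in[r^{n+1},1]$. Admissibility follows from \eqref{plateim}.

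For \eqref{pt2} take the products of classes $X=E'\times F'$ defined as in the proof of Theorem \ref{box}, with $N\geq4n/\ep$, and put $\Phi=r^{-n/N}\max_j\alpha_j\beta_j(r/b_j)^n$. Admissibility follows from Lemma \ref{prod}, and on $X$ the integral in \eqref{pt2} is $\gtrsim r^{n/N}\Phi$.
\end{proof}

By \eqref{pt1}, a typical rotation does at least as well as any given one.

\begin{theo}
Let $G\subset\R^{2n}$ be a Borel set. Then for almost all $g\in SO(n)$
$$\pkd S_gG=\sup_{h\in SO(n)}\pkd S_hG\quad\mbox{and}\quad\hdd S_gG=\sup_{h\in SO(n)}\hdd S_hG.$$
\end{theo}

\begin{proof}
Let $0<s<\pkd S_hG$. The analytic set $S_hG$ carries a probability measure whose upper local dimension is at least $s$ almost everywhere \cite{Cut}. By measurable selection, this measure is the image under $S_h$ of a measure on $G$. Restrict the latter to a compact subset of $G$ of positive mass, normalise and rescale. By \eqref{pt1}, for almost all $g$ its image under $S_g$ has upper local dimension at least $s$ almost everywhere, so $\pkd S_gG\geq s$. Now take a sequence of pairs $(h,s)$ with $s$ tending to the supremum. For Hausdorff dimension, use Frostman's lemma and lower local dimensions.
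\end{proof}

For convolutions, the almost sure packing dimension is the profile introduced by Falconer and Howroyd. Let $\pkd\mu$ be the essential infimum of the upper local dimension of $\mu$. Let $\pkd^n\mu$ be defined in the same way, with $\int\phi_r^n(p-q)\,d\mu(q)$ in place of $\mu(B(p,r))$. They showed in \cite{FH} that every orthogonal projection of $\mu$ onto an $n$-dimensional subspace has packing dimension at most $\pkd^n\mu$. Since $S_g$ is such a projection followed by a similarity, \eqref{pt2} gives our last result.

\begin{cor}
Let $\alpha$ and $\beta$ be compactly supported probability measures on $\R^n$. Then for almost all $g\in O(n)$
$$\pkd(\alpha*g\beta)\ =\ \pkd^n(\alpha\times\beta).$$
\end{cor}

\begin{thebibliography}{99}

\bibitem{BS} S. Bardwell-Evans and A. Sheffer. A reduction for the distinct distances problem in $\R^d$, {\it J. Combin. Theory Ser. A} {\bf 166} (2019), 171--225.

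\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg. On an extremal problem for polynomials in $n$ variables, {\it Math. USSR Izv.} {\bf 7} (1973), 345--356.

\bibitem{Cut} C. D. Cutler. Strong and weak duality principles for fractal dimension in Euclidean space, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 118} (1995), 393--410.

\bibitem{Du} J. Du. Restricted Marstrand's projection theorem for general families of linear subspaces, arXiv:2510.16671.

\bibitem{DZ} X. Du and R. Zhang. Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions, {\it Ann. of Math.} {\bf 189} (2019), 837--861.

\bibitem{ES} G. Elekes and M. Sharir. Incidences in three dimensions and distinct distances in the plane, {\it Combin. Probab. Comput.} {\bf 20} (2011), 571--608.

\bibitem{Fal} K. J. Falconer. A capacity approach to box and packing dimensions of projections and other images, arXiv preprint, 2017.

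\bibitem{Fal70} K. J. Falconer. Seventy years of fractal projections, arXiv:2602.22002.

\bibitem{FH} K. J. Falconer and J. D. Howroyd. Packing dimensions of projections and dimension profiles, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 121} (1997), 269--286.

\bibitem{GK} L. Guth and N. H. Katz. On the Erd\H os distinct distances problem in the plane, {\it Ann. of Math.} {\bf 181} (2015), 155--190.

\bibitem{How} J. D. Howroyd. Box and packing dimensions of projections and dimension profiles, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 130} (2001), 135--160.

\bibitem{Kah} J.-P. Kahane. Sur la dimension des intersections. In: {\it Aspects of Mathematics and its Applications}, North-Holland, 1986, 419--430.

\bibitem{Mar} J. M. Marstrand. Some fundamental geometrical properties of plane sets of fractional dimensions, {\it Proc. London Math. Soc. (3)} {\bf 4} (1954), 257--302.

\bibitem{Mat75} P. Mattila. Hausdorff dimension, orthogonal projections and intersections with planes, {\it Ann. Acad. Sci. Fenn. A Math.} {\bf 1} (1975), 227--244.

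\bibitem{Mat84} P. Mattila. Hausdorff dimension and capacities of intersections of sets in $n$-space, {\it Acta Math.} {\bf 152} (1984), 77--105.

\bibitem{Mat85} P. Mattila. On the Hausdorff dimension and capacities of intersections, {\it Mathematika} {\bf 32} (1985), 213--217.

\bibitem{Mat87} P. Mattila. Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets, {\it Mathematika} {\bf 34} (1987), 207--228.

\bibitem{MatG} P. Mattila. {\it Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MatF} P. Mattila. {\it Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.

\bibitem{Mat22} P. Mattila. Hausdorff dimension and projections related to intersections, {\it Publ. Mat.} {\bf 66} (2022), 305--323.

\bibitem{Tao} T. Tao. The Bochner--Riesz conjecture implies the restriction conjecture, {\it Duke Math. J.} {\bf 96} (1999), 363--375.

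\bibitem{WZ} H. Wang and J. Zahl. Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.

\bibitem{Wol} T. Wolff. Decay of circular means of Fourier transforms of measures, {\it Internat. Math. Res. Notices} (1999), 547--567.

\end{thebibliography}
\end{document}
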